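\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\par\nopagebreak\smallskip}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cl}[prop]{Claim}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}

\title{\bf On the genericity of the blow-up profile for a semilinear parabolic system with no gradient structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonnegative solutions of the parabolic Lane--Emden system in $N$ dimensions, with arbitrary superlinear exponents and arbitrary diffusivities. Viewing the blow-up time as a surface over the space of initial data, we show that its non-characteristic points form an open set, on which blow-up follows the associated ODE. We then show that, for an open and dense set of data vanishing at infinity, blow-up occurs at a single point with the profile found by Ghoul, Nguyen and Zaag. This proves their genericity conjecture in that class of data.
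\end{abstract}

\section{Introduction}
We study nonnegative solutions of the following system in $\R^N$:
\begin{equation}\label{equ}
\left\{\begin{array}{l}
\partial_t u_1=\Delta u_1+u_2^p,\\
\partial_t u_2=\mu\Delta u_2+u_1^q,
\end{array}\right.
\qquad\mbox{with } p>1,\ q>1,\ \mu>0,\ N\ge1.
\end{equation}
We write it as $\partial_tU=D\Delta U+F(U)$, where $U=(u_1,u_2)$, $D=\diag(d_1,d_2)=\diag(1,\mu)$ and $F(U)=(u_2^p,u_1^q)$. We set $\one=(1,1)$ and $|U|=\max_i|u_i|$, and vector inequalities are meant componentwise.

Every bounded $U_0\ge0$ gives a solution with a maximal time $T=T(U_0)$, and $\|U(t)\|_{L^\infty}\to\infty$ as $t\to T$ if $T<\infty$. The function $U_0\mapsto T(U_0)$ is nonincreasing, and lower semicontinuous in $L^\infty$. A point $x_0$ is a blow-up point if $U$ is unbounded in every neighborhood of $(x_0,T)$. Our space of data is
\[
X=\{U_0\in C(\R^N)^2\;|\;U_0\ge0,\ U_0(x)\to0\mbox{ as }|x|\to\infty\},
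\]
with the uniform topology.

\medskip

The associated ODE has the solution $(T-t)^{-\Lambda}\Gamma$, where
\[
\Lambda=\diag(\alpha_1,\alpha_2),\qquad \alpha_1=\frac{p+1}{pq-1},\qquad\alpha_2=\frac{q+1}{pq-1},
\]
and $\Gamma=(\Gamma_1,\Gamma_2)$ is the positive solution of $F(\Gamma)=\Lambda\Gamma$. Blow-up is of type I if $(T-t)^\Lambda U$ is bounded. In the similarity variables
\begin{equation}\label{defw}
W_{x_0}(y,s)=(T-t)^\Lambda U(x,t),\qquad y=\frac{x-x_0}{\sqrt{T-t}},\qquad s=-\log(T-t),
\end{equation}
the function $W=W_{x_0}=(w_1,w_2)$ satisfies
\begin{equation}\label{eqw}
\partial_sW=\LL W-\Lambda W+F(W),\qquad \LL=\diag(\LL_1,\LL_2),\qquad\LL_i=d_i\Delta-\tfrac12y\cdot\nabla.
\end{equation}

For the scalar equation $\partial_tu=\Delta u+u^p$, the analysis of blow-up starts from the Lyapunov functional of Giga and Kohn \cite{GK85,GK89}. Herrero and Vel\'azquez \cite{HV} proved that one particular profile is generic when $N=1$. See \cite{FMZ,Har} for the stability of that profile, and Matano and Merle \cite{MM} for generic behavior in the radial supercritical case.

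No such functional is known for system \eqref{equ}. When $\mu=1$, and under restrictions on $p$ and $q$, Andreucci, Herrero and Vel\'azquez \cite{AHV} obtained the blow-up rate and classified the local behaviors, and Zaag \cite{Z} proved a Liouville theorem. Deng \cite{D} obtained the rate for solutions increasing in time. Single-point blow-up for radially decreasing solutions was studied by Souplet \cite{S} and by Mahmoudi, Souplet and Tayachi \cite{MST}.

For all $p$, $q$ and $\mu$, Ghoul, Nguyen and Zaag \cite{GNZ} constructed a stable solution with a single blow-up point $x_0$ such that, for $i=1,2$,
\begin{equation}\label{profile}
\sup_{x\in\R^N}\left|(T-t)^{\alpha_i}u_i(x,t)-\Gamma_i\left(1+\frac{b|x-x_0|^2}{(T-t)|\log(T-t)|}\right)^{-\alpha_i}\right|\le\frac{C}{\sqrt{|\log(T-t)|}}
\end{equation}
as $t\to T$, and
\begin{equation}\label{final}
\lim_{t\to T}u_i(x,t)\sim\Gamma_i\left(\frac{b|x-x_0|^2}{2|\log|x-x_0||}\right)^{-\alpha_i}\quad\mbox{as }x\to x_0,
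\end{equation}
where
\begin{equation}\label{defb}
b=\frac{(pq-1)(2pq+p+q)}{4pq(p+1)(q+1)(1+\mu)}.
\end{equation}
In the remark following their stability theorem, they conjectured that this behavior is generic. They pointed out that a first step would be a classification of blow-up behaviors, which was available only for $\mu=1$. We prove the conjecture in $X$:

\begin{thm}[Genericity of the blow-up profile]\label{thgen}
There is an open and dense set $\RR_0\subset X$ such that, for all $U_0\in\RR_0$, the solution blows up in finite time at exactly one point $x_0$ and satisfies \eqref{profile} and \eqref{final}.

Moreover, any $U_0\in X$ with $T(U_0)<\infty$ is the limit of data $U_{0,n}\in\RR_0$ such that $U_{0,n}\ge U_0$ and $T(U_{0,n})\to T(U_0)$.
\end{thm}
\begin{nb}
No upper bound is imposed on $p$, $q$ or $N$. There is no assumption of symmetry or monotonicity, and none on the blow-up rate. In particular, data leading to type II blow-up, or to several blow-up points, form a nowhere dense set.
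\end{nb}
\begin{nb}
The system in \cite{GNZ} is written for solutions of any sign. We use the convexity of $F$ throughout, and the sign-changing case remains open.
\end{nb}

To describe $\RR_0$, we transfer the notion of non-characteristic point from wave equations to the graph of $U_0\mapsto T(U_0)$. A {\it weight} for $U_0$ is a bounded function $\varphi>0$ such that $\log\varphi$ is $1$-Lipschitz and $|U_0|\le C\varphi$. We say that $U_0\in X$ is {\it non-characteristic} if $T(U_0)<\infty$ and, for some weight $\varphi$ and some $K>0$,
\begin{equation}\label{nonchar}
T(U_0+\lambda\varphi\one)\ge T(U_0)-K\lambda\quad\mbox{for all small }\lambda>0.
\end{equation}
Let $\RR$ be the set of such data. A blow-up point $x_0$ is {\it nondegenerate} if
\begin{equation}\label{ndeg}
s\,[W_{x_0}(y,s)-W_{x_0}(0,s)]\to-b|y|^2\Lambda\Gamma\quad\mbox{locally uniformly as }s\to\infty.
\end{equation}
We set
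\[
\RR_0=\{U_0\in\RR\;|\;U\mbox{ has exactly one blow-up point, and it is nondegenerate}\}.
\]

\begin{thm}[Openness of $\RR$ and $\RR_0$ and blow-up behavior]\label{thopen}\ \\
(i) The set $\RR$ is open in $X$, and $T$ is continuous on $\RR$. If $U_0\in\RR$, blow-up is of type I, and $W_{x_0}(s)\to\Gamma$ locally uniformly at every blow-up point $x_0$.\\
(ii) The set $\RR_0$ is open in $X$.\\
(iii) If $U_0\in\RR_0$, then \eqref{profile} and \eqref{final} hold.
\end{thm}

The strategy comes from the work of Merle and Zaag \cite{MZ15} on the semilinear wave equation. They find non-characteristic points by sliding cones under the blow-up surface, identify limits in similarity variables by a rigidity theorem, and obtain openness by trapping the solution near its profile. We carry out this scheme over the space of data. Sliding a paraboloid gives more than sliding a cone: at the contact point, the first variation of $T$ forces a single blow-up point, and the second variation forces nondegeneracy.

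The Lyapunov functional is replaced by the following result:

\begin{thm}[A rigidity theorem for system \eqref{equ}]\label{thrig}
Let $U\ge0$ solve \eqref{equ} on $\R^N\times(-\infty,0)$. Assume that $(-t)^\Lambda U$ is bounded and that $\partial_tU\ge0$. Then either $U\equiv0$, or $U=(T_0-t)^{-\Lambda}\Gamma$ for some $T_0\ge0$.
\end{thm}

Two further difficulties come from the case $\mu\neq1$:\\
- The argument of Friedman and McLeod \cite{FM} for the blow-up rate needs $F(U)$ to be a subsolution of the linearized system, and this property is lost. We use instead that $\Delta U$ is a supersolution.\\
- The linearized operator at $\Gamma$ is not self-adjoint, and its two components have different Gaussian weights. We treat it as the generator of a Markov process.

\medskip

Several tools are adapted from earlier work. Lemma \ref{lemzero} is a version of the threshold criterion of \cite{GK89}; see \cite{S,MST,GNZ} for systems. The comparison of modes in Section \ref{secdyn} follows \cite{FK,V93,MZ98,FMZ}, with polynomial weights as in \cite{BK}. Moving the center of the similarity variables to extend the profile goes back to \cite{V92}. Proving rigidity through the convexity of the limiting solution is an idea of Caffarelli and Friedman \cite{CF}.

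\medskip

The paper has four more sections:\\
- Section \ref{secdyn} describes the solutions of \eqref{eqw} near $0$ and near $\Gamma$;\\
- Section \ref{secopen} derives Theorem \ref{thopen} from Theorem \ref{thrig};\\
- Section \ref{secgen} derives Theorem \ref{thgen} from Theorem \ref{thopen};\\
- Section \ref{secrig} proves Theorem \ref{thrig}.\\
Three technical lemmas are proved in the appendices.

\section{Behavior of solutions of system \eqref{eqw} near $0$ and near $\Gamma$}\label{secdyn}
Fix $M\ge\max(1,|\Gamma|)$. In this section, all solutions of \eqref{eqw} satisfy $0\le W\le M\one$, and constants may depend on $M$. By parabolic regularity, one unit of time after their initial time, such solutions have bounded second space derivatives and form a precompact family in $C^{2,1}_{\rm loc}$.

The linear systems that we meet have the form
\begin{equation}\label{lin}
\partial_sZ=\LL Z+\mathcal C(y,s)Z,\qquad\mathcal C_{12},\,\mathcal C_{21}\ge0,\qquad\sum_{i,j}|\mathcal C_{ij}|\le M_1,
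\end{equation}
where $M_1\ge1$ depends only on $M$, $p$ and $q$. The comparison principle holds for their solutions of polynomial growth. We set
\[
\psi(y)=(1+|y|^2)^{1/2},\qquad\|g\|_n=\sup_y|g|\psi^{-n},\qquad m=4(M_1+2),\qquad\|g\|=\|g\|_m.
\]
The next two lemmas are proved in Appendix \ref{appmax}.

\begin{lem}[Weighted maximum principles]\label{lemmax}
There is $R>0$ with the following properties.\\
(i) If $Z$ solves \eqref{lin}, then $|Z(y,s+\tau)|\le(e^{-\tau}\psi^m+Ce^{M_1\tau})\|Z(s)\|$ for $\tau\ge0$.\\
(ii) Moreover, $\|Z(s+\tau)\|\le\|Z(s)\|+\sup\{|Z(y,s')|\;|\;|y|\le R,\ s\le s'\le s+\tau\}$.\\
(iii) A bounded supersolution of \eqref{lin} on $\R^N\times(-\infty,s_0]$ which is nonnegative for $|y|\le R$ is nonnegative everywhere.
\end{lem}

\begin{lem}[Behavior near $0$]\label{lemzero}
There are $\epsilon_0,R_0,k>0$ such that, if $W$ and $\tilde W$ solve \eqref{eqw} for $s\ge s_0$, and $|W(y,s_0)|\le\epsilon_0$, $|\tilde W(y,s_0)|\le\epsilon_0$ for $|y|\le R_0$, then
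\[
\|w_i(s)-\tilde w_i(s)\|_k\le Ce^{-\alpha_i(s-s_0)}\|W(s_0)-\tilde W(s_0)\|\quad\mbox{for }s\ge s_0,\ i=1,2.
\]
\end{lem}

\subsection{The linearized operator at $\Gamma$}
Set $E=\diag(\alpha_1\Gamma_1,\alpha_2\Gamma_2)$ and $Q=E^{-1}(W-\Gamma)$. Set also $k_1=\alpha_1+1=p\alpha_2$ and $k_2=\alpha_2+1=q\alpha_1$. Then
\begin{equation}\label{eqq}
\partial_sQ=(\A+1)Q+B(Q),\qquad\A=\LL+J,\qquad J=\begin{pmatrix}-k_1&k_1\\k_2&-k_2\end{pmatrix},
\end{equation}
where
\[
B(Q)=\big((1+\alpha_2Q_2)^p-1-k_1Q_2,\ (1+\alpha_1Q_1)^q-1-k_2Q_1\big).
\]
The quadratic part of $B$ is $B_0(Q)=\frac12(c_1Q_2^2,c_2Q_1^2)$, with $c_1=p(p-1)\alpha_2^2$ and $c_2=q(q-1)\alpha_1^2$. On the range $0\le W\le M\one$, we have $|B(Q)-B_0(Q)|\le C|Q|^3$ and $|B'(Q)-B_0'(Q)|\le C|Q|^2$.

For a symmetric $N\times N$ matrix $A$, we set
\[
H_A(y)=\tfrac12(Ay\cdot y)\one-(\tr A)\,\omega,\qquad\omega=(1+J)^{-1}(1,\mu).
\]
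The following is proved in Appendix \ref{appA}.

\begin{lem}[Properties of $\A$]\label{lemA}
There are positive radial Schwartz functions $\rho_1,\rho_2$ such that the following holds with $\mean g=\int(g_1\rho_1+g_2\rho_2)\,dy$.\\
(i) The maps
\[
\Pi_0g=\mean g\one,\qquad\Pi_1g=(\mean{\nabla g}\cdot y)\one,\qquad\Pi_2g=H_{\mean{\nabla^2g}}
\]
are mutually annihilating projections, and $\Pi_je^{\tau\A}=e^{\tau\A}\Pi_j=e^{-j\tau/2}\Pi_j$. For $n\ge3$ and $\tau\ge0$,
\begin{equation}\label{gap}
\|e^{\tau\A}(1-\Pi_0-\Pi_1-\Pi_2)g\|_n\le C_ne^{-5\tau/4}\|g\|_n.
\end{equation}
(ii) For all $A$ and all $\zeta\in\R^N$, we have $2b\,\mean{\nabla[(\zeta\cdot y)B_0'(H_A)\one]}=A\zeta$.
\end{lem}

Derivatives inside $\mean\cdot$ are moved onto $\rho_i$, so these functionals are bounded for every norm $\|\cdot\|_n$.

For $j\in\{0,1,2\}$, consider
\begin{equation}\label{linj}
\partial_sZ=(\A+\tfrac j2+V)Z,
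\end{equation}
where $V(y,s)$ is an average of values of $B'$ over the range $0\le W\le M\one$. This system has the form \eqref{lin}. For example, $Q$ solves \eqref{linj} with $j=2$ and $V=\int_0^1B'(\theta Q)\,d\theta$, and then $\|V\|_1\le C\|Q\|_1$.

\begin{lem}[One step of the linear flow]\label{lemstep}
For every $\eta>0$, there are $L\ge6$ and $\epsilon>0$ such that, if $Z$ solves \eqref{linj} with $\|V\|_1\le\epsilon$ on $[s,s+2L]$, then for all $\tau\in[L,2L]$,
\[
\Big\|Z(s+\tau)-\sum_{i\le j}e^{(j-i)\tau/2}\Pi_iZ(s)\Big\|\le\eta\|Z(s)\|.
\]
\end{lem}
\begin{proof}
Assume $\|Z(s)\|=1$, and let $\mathcal E$ be the difference to be estimated. By Lemma \ref{lemmax}(i), $\|VZ\|_{m+1}\le C_L\epsilon$ on $[s,s+2L]$. Duhamel's formula and Lemma \ref{lemA} then give
\[
|\mathcal E|\le(Ce^{-L/4}+C_L\epsilon\psi)\psi^m.
\]
Lemma \ref{lemmax}(i) also gives $|\mathcal E|\le e^{-L}\psi^m+C_L\psi^2$. Choose $L$ large. The second bound is then sufficient outside a large ball, and the first is sufficient inside that ball if $\epsilon$ is small.
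\end{proof}

For $j\in\{1,2\}$, we measure the unstable, neutral and stable parts of $Z$ by
\[
n_+=\sum_{i<j}\|\Pi_iZ\|,\qquad n_0=\|\Pi_jZ\|,\qquad n_-=\Big\|Z-\sum_{i\le j}\Pi_iZ\Big\|.
\]

\begin{lem}[Dominance of the neutral part]\label{lemcone}
For every $\delta\in(0,\frac12]$, there are $L,\epsilon>0$ such that the following holds for solutions of \eqref{linj} with $\|V(s)\|_1\le\epsilon$ for $s\ge s_0$.\\
(i) If $\|Z(s)\|$ is bounded, then
\begin{equation}\label{temp}
n_+\le\delta(n_0+n_-)\quad\mbox{for all }s\ge s_0.
\end{equation}
(ii) If \eqref{temp} holds and $n_-<n_0$ at some time $s_1\ge s_0$, then $n_-<n_0$ and $\|Z-\Pi_jZ\|\le2\delta\|\Pi_jZ\|$ for all $s\ge s_1+L$. Moreover, $\|\Pi_jZ(s_1+L)-\Pi_jZ(s_1)\|\le\delta\|\Pi_jZ(s_1)\|$.\\
(iii) If \eqref{temp} holds and $n_0\le n_-$ for all $s\ge s_0$, then $\|Z(s)\|$ decays exponentially.
\end{lem}
\begin{proof}
Let $n=n_++n_0+n_-$, and let primes denote values at time $s+\tau$, where $\tau\in[L,2L]$. By Lemma \ref{lemstep}, we may arrange that
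\[
n_+'\ge20n_+-\tfrac\delta8n,\qquad\|\Pi_jZ'-\Pi_jZ\|+n_-'\le\tfrac\delta8n.
\]
Every time in $[s+L,\infty)$ is reached from $s$ by such steps.

(i) If $n_+>\delta(n_0+n_-)$, then $n_+'\ge19n_+$ and $\delta(n_0'+n_-')\le2n_+$. The inequality persists, and $n_+$ is unbounded.

(ii) If $n_-<n_0$, then $n\le3n_0$. Hence $n_0'\ge\frac34n_0$ and $n_-'\le\frac\delta2n_0'$. We conclude by \eqref{temp} and iteration.

(iii) Here $n'\le3n_-'\le n/2$.
\end{proof}

\subsection{Solutions converging to $\Gamma$}
Define the symmetric matrix $A(s)$ by $\Pi_2Q=2bH_A$. Let $\lambda_1\le\dots\le\lambda_N$ be its eigenvalues and $|A|$ its operator norm. Since $\partial_eH_A=(Ae\cdot y)\one$, Lemma \ref{lemA}(ii) gives $2b\mean{\nabla^2B_0(H_A)}=A^2$. Projecting \eqref{eqq}, we get
\begin{equation}\label{eqA}
|\dot A-A^2|\le C\|Q\|^3+C\|Q\|\,\|Q-\Pi_2Q\|_{2m}.
\end{equation}
The $\lambda_i$ are locally Lipschitz. By Weyl's inequality, $|\dot\lambda_i-\lambda_i^2|\le|\dot A-A^2|$ almost everywhere.

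\begin{prop}[Classification of the behaviors near $\Gamma$]\label{propclass}
Assume that $W(s)\to\Gamma$ locally uniformly, and set $S=sA$. Then, as $s\to\infty$,
\[
\|Q\|=O(1/s),\qquad\|Q-\Pi_2Q\|=o(1/s),\qquad S^2+S\to0,\qquad s\dot S\to0,
\]
and each $s\lambda_i$ tends to $0$ or to $-1$. If $n_-<n_0$ at arbitrarily large times, then $s\lambda_1\to-1$. Finally, \eqref{ndeg} holds if and only if $S\to-{\rm Id}$.
\end{prop}
\begin{proof}
Since $Q$ is bounded, we have $\|Q\|_1\to0$. Thus Lemma \ref{lemcone} applies to $Q$ for every $\delta$, from some time on. If $n_0\le n_-$ for all large $s$, then $Q$ decays exponentially, and the estimates follow from \eqref{eqA}.

Otherwise, $A\ne0$ for large $s$, $\|Q-\Pi_2Q\|=o(|A|)$, and $\dot\lambda_i=\lambda_i^2+o(|A|^2)$. The sum $\lambda_1+\lambda_N$ is eventually increasing and tends to $0$, so it is negative. Hence $|A|=-\lambda_1$ and $(1/\lambda_1)^{\displaystyle\cdot}\to-1$, which gives $s\lambda_1\to-1$.

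Each $x=s\lambda_i$ is therefore bounded and satisfies $s\dot x=x+x^2+o(1)$. At late times, it crosses any given level other than $0$ and $-1$ in one direction only. So it converges, and its limit is $0$ or $-1$. Thus $S^2+S\to0$, and $s\dot S=S+S^2+o(1)\to0$.

In both cases, $s[Q(y,s)-Q(0,s)]=b(Sy\cdot y)\one+o(1)$ locally uniformly. This proves the last statement.
\end{proof}

\section{Openness of $\RR$ and $\RR_0$ and the blow-up profile}\label{secopen}
We prove Theorem \ref{thopen} here, taking Theorem \ref{thrig} for granted.

The linearized system around a solution $U$ is
\begin{equation}\label{linu}
\partial_tz=D\Delta z+F'(U)z.
\end{equation}
It preserves order, and $\partial_tU$ solves it. Since $F$ is convex, $\tilde U-U$ is a supersolution of \eqref{linu} for any other solution $\tilde U\ge0$. Hence, for solutions $z$ of \eqref{linu},
\begin{equation}\label{convex}
z(t_0)\le\tilde U(t_0)-U(t_0)\quad\Longrightarrow\quad z(t)\le\tilde U(t)-U(t)\mbox{ for }t\ge t_0,
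\end{equation}
as long as $U$ and $\tilde U$ both exist.

\subsection{Uniform estimates near a non-characteristic datum}
Let $\mathcal F_M$ be the set of solutions with $U_0\in X$ and $1/M<T<\infty$ such that
\[
|(T-t)^\Lambda U|\le M\quad\mbox{and}\quad\partial_tU\ge-M\one\qquad\mbox{for }T-1/M\le t<T.
\]

\begin{prop}[Uniform rate and almost monotonicity]\label{propunif}
If $\hat U_0\in\RR$, then $T$ is continuous at $\hat U_0$. Moreover, for some $M$, all $U_0\in X$ close to $\hat U_0$ satisfy $U_0\in\RR$ and $U\in\mathcal F_M$.
\end{prop}
\begin{proof}
Let $\hat T=T(\hat U_0)$ and $t_0=\hat T/2$, and let $\varphi$ and $K$ be as in \eqref{nonchar}.

\step{Step 1: A solution that lives longer than $\hat U$}
Since $\log\varphi$ is Lipschitz, $e^{td_i\Delta}\varphi$ is comparable to $\varphi$ for $t\le t_0$. Hence $|\hat U|\le C\varphi$ on $[0,t_0]$. Also, the solution $z^\varphi$ of \eqref{linu} around $\hat U$ with data $\varphi\one$ satisfies $z^\varphi\ge c\varphi\one$ there. Interior $L^r$ and Schauder estimates on cylinders of fixed size give, for some $\gamma>0$ and small $\theta>0$,
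\[
|\hat U(t_0-\theta)-\hat U(t_0)+\theta\partial_t\hat U(t_0)|\le C\theta^{1+\gamma}\varphi.
\]
Let $\hat U^\lambda$ be the solution with data $\hat U_0+\lambda\varphi\one$, and let $\theta=2K\lambda$. We fix $\lambda$ so small that \eqref{nonchar} holds and, by \eqref{convex},
\[
\hat U^\lambda(t_0-\theta)\ge\hat U(t_0-\theta)+\lambda z^\varphi(t_0-\theta)\ge\hat U(t_0)-\theta\partial_t\hat U(t_0).
\]
By \eqref{nonchar}, the solution $\hat U^\lambda(\cdot-\theta)$ is bounded on $[t_0,T^*]$, where $T^*=\hat T+K\lambda/2$. For some small $\delta>0$, the same is true of the solution $U^*$ with $U^*(t_0)=\hat U^\lambda(t_0-\theta)+2\delta\one$. By continuous dependence, all $U_0$ close to $\hat U_0$ satisfy
\begin{equation}\label{ustar}
U^*(t_0)-U(t_0)\ge\delta\one-\theta\partial_tU(t_0).
\end{equation}

\step{Step 2: A differential inequality}
From now on, constants are uniform in $U_0$. Let $T'=\min(T(U_0),T^*)$, and let $z^*\ge0$ solve \eqref{linu} around $U$ with $z^*(t_0)=\one$. By \eqref{convex} and \eqref{ustar},
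\begin{equation}\label{zstar}
\delta z^*-\theta\partial_tU\le U^*-U\le C\one\quad\mbox{on }[t_0,T').
\end{equation}
In particular, $\partial_tU\ge-C\one$.

Apply \eqref{convex} to the two translates $U(\cdot\pm h)$ and add the results. Since $\nabla^2U(t_0)$ is bounded, we get
\[
U(\cdot+h)+U(\cdot-h)-2U\ge-C|h|^2z^*.
\]
Therefore $\Delta U\ge-Cz^*$. By comparison, we also have $\partial_tU\le Cz^*$. It follows that $F(U)=\partial_tU-D\Delta U\le Cz^*$. With \eqref{zstar}, this gives
\begin{equation}\label{odi}
\partial_tU\ge cF(U)-C\one\quad\mbox{on }[t_0,T').
\end{equation}

\step{Step 3: The blow-up rate and the continuity of $T$}
Fix $x$ and $t\in[t_0,T')$. Set $h=T'-t$ and $X_i(\tau)=h^{\alpha_i}u_i(x,t+h\tau)$. By \eqref{odi},
\[
X_1'\ge cX_2^p-C,\qquad X_2'\ge cX_1^q-C\quad\mbox{on }[0,1).
\]
If one of the $X_i(0)$ is large, then both $X_i$ are large on $[\frac12,1)$. On that interval, Young's inequality gives
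\begin{equation}\label{young}
(X_1X_2)'\ge\tfrac c2(X_1^{q+1}+X_2^{p+1})\ge c'(X_1X_2)^\nu,\qquad\frac1\nu=\frac1{p+1}+\frac1{q+1}<1.
\end{equation}
Then $X_1X_2$ blows up before $\tau=1$, which is impossible. Hence $|(T'-t)^\Lambda U|\le C$ on $[t_0,T')$.

Let $0<\eta<T^*-\hat T$. Choose $t_1<\hat T$ such that $\|\hat U(t_1)\|_{L^\infty}$ is very large, depending on $\eta$. For $U_0$ close enough to $\hat U_0$, the bound just proved forces $T'-t_1<\eta$. Thus $T(U_0)=T'<\hat T+\eta$. Together with lower semicontinuity, this shows that $T$ is continuous at $\hat U_0$. It also shows that $U\in\mathcal F_M$, with a uniform $M$.

\step{Step 4: Nearby data are non-characteristic}
For $\epsilon\in(0,1)$, convexity shows that $(1-\epsilon)U+\epsilon U^*$ is a supersolution of \eqref{equ} on $[t_0,T(U_0))$. By \eqref{ustar}, its value at $t_0$ is at least $U(t_0)+\epsilon(\delta\one-\theta\partial_tU(t_0))$.

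At time $t_0-\epsilon\theta$, the solution with data $U_0+\lambda\one$ is at most
\[
U(t_0)-\epsilon\theta\partial_tU(t_0)+(C\lambda+o(\epsilon))\one.
\]
Taking $\lambda=\delta\epsilon/(2C)$ with $\epsilon$ small, we get $T(U_0+\lambda\one)\ge T(U_0)-\epsilon\theta$ by comparison. This is \eqref{nonchar} with the weight $\varphi=1$.
\end{proof}

\subsection{Convergence to $\Gamma$}
Enlarging $M$ if necessary, we assume that $M\ge\max(1,|\Gamma|)$.

\begin{prop}[Uniform convergence in similarity variables]\label{propconv}\ \\
(i) Every $U\in\mathcal F_M$ has a blow-up point, and is bounded outside any neighborhood of its set of blow-up points.\\
(ii) As $s\to\infty$, $W_{x_0}(s)\to\Gamma$ in $C^2_{\rm loc}$, uniformly in $U\in\mathcal F_M$ and in the blow-up point $x_0$.\\
(iii) Let $U_n,U\in\mathcal F_M$ satisfy $U_n(0)\to U(0)$ and $T_n\to T$. If $x_n$ is a blow-up point of $U_n$, then $(x_n)$ is bounded, and its limit points are blow-up points of $U$.
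\end{prop}
\begin{proof}
Suppose that $|W_{x_0}(y,s_0)|\le\epsilon_0$ for $|y|\le R_0+1$, at some time $s_0\ge\log M$. Apply Lemma \ref{lemzero} to $W_x$ and $\tilde W=0$, for $|x-x_0|\le e^{-s_0/2}$. We find that $u_i(x,t)\le Ce^{\alpha_is_0}$ up to time $T$. Since $U(t)$ vanishes at infinity, this applies to all large $|x_0|$ with the same $s_0$, and (i) follows.

The same argument shows that every blow-up point satisfies
\begin{equation}\label{low}
\sup_{|y|\le R_0+1}|W_{x_0}(y,s)|\ge\epsilon_0\quad\mbox{for all }s\ge\log M.
\end{equation}
Conversely, \eqref{low} implies that $x_0$ is a blow-up point. For fixed $t<T$, $U_n(t)$ converges uniformly to $U(t)$, which vanishes at infinity. So \eqref{low} gives (iii).

For (ii), take any $U_n\in\mathcal F_M$, blow-up points $x_n$, and $s_n\to\infty$. A subsequence of $W_{n,x_n}(\cdot,s_n+\cdot)$ converges in $C^{2,1}_{\rm loc}$ to a bounded solution $W$ of \eqref{eqw} on $\R^N\times\R$. The inequality $\partial_tU_n\ge-M\one$ reads
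\[
D\Delta W_n+F(W_n)\ge-Me^{-s(\Lambda+1)}\one.
\]
Hence the solution of \eqref{equ} associated with $W$ is nondecreasing in time. By Theorem \ref{thrig}, either $W=0$ or $W=(1+T_0e^s)^{-\Lambda}\Gamma$. Since $W$ satisfies the bound in \eqref{low} for all $s$, we must have $W=\Gamma$.
\end{proof}

Theorem \ref{thopen}(i) follows from Propositions \ref{propunif} and \ref{propconv}.

\subsection{Openness of $\RR_0$}
\begin{proof}[Proof of Theorem \ref{thopen}(ii)]
Let $\hat U_0\in\RR_0$, with blow-up point $\hat x$, and let $U_n(0)\to\hat U_0$ in $X$. For large $n$, we have $U_n(0)\in\RR$ and $U_n\in\mathcal F_M$. Moreover, $T_n\to\hat T$, and all the blow-up points of $U_n$ tend to $\hat x$. We show that $U_n(0)\in\RR_0$ for large $n$.

\step{Step 1: Every blow-up point of $U_n$ is nondegenerate}
Fix a small $\delta$, with $L$ and $\epsilon$ given by Lemma \ref{lemcone}. By Proposition \ref{propconv}(ii), there is $s_0$ such that $\|V\|_1\le\epsilon$ and $\|Q\|\le\delta$ for $s\ge s_0$, at every blow-up point of every $U_n$.

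By Proposition \ref{propclass}, we can fix $s_1\ge s_0$ such that, for $\hat U$,
\[
n_-<n_0\mbox{ at time }s_1,\qquad2\lambda_N<\lambda_1\mbox{ at time }s_1+L.
\]
By continuity, these inequalities hold at every blow-up point of $U_n$, for large $n$. Lemma \ref{lemcone} and \eqref{eqA} then give, for $s\ge s_1+L$,
\begin{equation}\label{trap}
n_-<n_0,\qquad\|Q-2bH_A\|\le C\delta|A|,\qquad|\dot A-A^2|\le C\delta|A|^2.
\end{equation}
Near a time where $2\lambda_N=\lambda_1$, we would have
\[
(2\lambda_N-\lambda_1)^{\displaystyle\cdot}\le2\lambda_N^2-\lambda_1^2+C\delta\lambda_1^2<0.
\]
Therefore $2\lambda_N<\lambda_1\le\lambda_N<0$ for all $s\ge s_1+L$. Proposition \ref{propclass} gives $s\lambda_1\to-1$, and then $s\lambda_N\to-1$. Thus \eqref{ndeg} holds.

\step{Step 2: $U_n$ has only one blow-up point}
Suppose that $x_n\ne x_n'$ are blow-up points, with associated functions $Q$ and $\tilde Q$. Choose $s$ such that $e=(x_n'-x_n)e^{s/2}$ is a unit vector. For large $n$, we have $s\ge s_1+L$.

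Since $\tilde Q(y,s)=Q(y+e,s)$, \eqref{trap} gives
\[
\mean{\nabla\tilde Q}=2bAe+O(\delta|A|),\qquad\|\tilde Q\|\le C|A|,
\]
and $|Ae|\ge|A|/2>0$ by Step 1. However, \eqref{temp} applied to $\tilde Q$ gives $|\mean{\nabla\tilde Q}|\le C\delta\|\tilde Q\|$. This is impossible if $\delta$ is small.
\end{proof}

\subsection{The blow-up profile}
\begin{proof}[Proof of Theorem \ref{thopen}(iii)]
We may assume that $x_0=0$.

\step{Step 1: Refined expansion at the blow-up point}
By Proposition \ref{propclass}, $\|B(Q)\|_{2m}=O(s^{-2})$. In \eqref{eqq}, integrate the equations for $\Pi_0Q$ and $\Pi_1Q$ backward from $s=\infty$. Integrate the equation for the stable part forward, using \eqref{gap}. We obtain $\|Q-\Pi_2Q\|_{2m}=O(s^{-2})$.

By \eqref{eqA}, $\dot A=A^2+O(s^{-3})$. Since $sA\to-{\rm Id}$, this gives $(A^{-1})^{\displaystyle\cdot}=-{\rm Id}+O(1/s)$. Hence
\begin{equation}\label{refined}
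\Big\|Q(s)+\frac{2b}sH_{\rm Id}\Big\|_{2m}\le C\frac{\log s}{s^2}.
\end{equation}

\step{Step 2: Comparison with an ODE solution at nearby centers}
For small $\xi\ne0$, set $s_1=-2\log|\xi|$, $\theta=b/s_1$ and $\sigma=s-s_1$. The function $\bar W=(1+\theta e^\sigma)^{-\Lambda}\Gamma$ solves \eqref{eqw}. We claim that
\begin{equation}\label{match}
|w_{\xi,i}(0,s)-\bar w_i(s)|\le Cs_1^{-1/2}(1+\theta e^\sigma)^{-\alpha_i}\quad\mbox{for all }\sigma\ge0.
\end{equation}
Let $Y=E^{-1}(W_\xi-\bar W)$ and $f(\sigma)=\|Y(s)\|$. We have $W_\xi(y,s_1)=W_0(y+\xi/|\xi|,s_1)$ and $\mean{H_{\rm Id}(\cdot+\xi/|\xi|)}=\frac12$. Therefore, by Proposition \ref{propclass} and \eqref{refined},
\[
f(0)\le\frac C{s_1},\qquad|\mean{Y(s_1)}|\le C\frac{\log s_1}{s_1^2}.
\]
The function $Y$ solves \eqref{linj} with $j=2$ and $|V|\le C(\theta e^\sigma+|Y|)$. Duhamel's formula and Lemma \ref{lemA} bound $\|Y(s)\|_{2m}$, and Lemma \ref{lemmax}(ii) transfers the bound to $f$:
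\[
f(\sigma)\le C_1\left(\frac{e^{\sigma/2}}{s_1}+\frac{e^\sigma\log s_1}{s_1^2}+\int_0^\sigma e^{\sigma-\sigma'}\big(\theta e^{\sigma'}+f(\sigma')\big)f(\sigma')\,d\sigma'\right).
\]
Consider the range $\theta e^\sigma\le1/(6C_1)$, where $e^{\sigma/2}\le C\sqrt{s_1}$. If $f(\sigma')\le3C_1e^{\sigma'/2}/s_1$ on $[0,\sigma]$, the right-hand side is at most
\[
C_1\frac{e^{\sigma/2}}{s_1}\left(2+O\Big(\frac{\log s_1}{\sqrt{s_1}}\Big)\right).
\]
For small $\xi$, a continuity argument gives $f\le Cs_1^{-1/2}$ in this range.

Fix $\Theta$ such that $|\bar W|\le\epsilon_0/2$ when $\theta e^\sigma=\Theta$. That time is reached after a further interval of bounded length. By Lemma \ref{lemmax}(i), the bound $f\le Cs_1^{-1/2}$ persists until then. At that time, Lemma \ref{lemzero} applies to $W_\xi$ and $\bar W$, and \eqref{match} follows.

\step{Step 3: Conclusion}
In the original variables, \eqref{match} says that for $T-t\le|\xi|^2$,
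\[
u_i(\xi,t)=\Gamma_i\left(T-t+\frac{b|\xi|^2}{2|\log|\xi||}\right)^{-\alpha_i}\left(1+O(|\log|\xi||^{-1/2})\right).
\]
The limit as $t\to T$ exists by parabolic regularity, and we get \eqref{final}.

To prove \eqref{profile} at $x=\xi$, set $y=\xi e^{s/2}$ and distinguish three cases:\\
- If $|y|\le1$, we use $\|Q\|=O(1/s)$.\\
- If $\xi$ stays away from $0$, then $U$ is bounded, and both terms in \eqref{profile} are exponentially small in $s$.\\
- Otherwise \eqref{match} applies, with $e^\sigma=|y|^2$. If $\sigma\le\sqrt s$, then $s/s_1=1+O(s^{-1/2})$, and \eqref{profile} follows. If $\sigma\ge\sqrt s$, both terms are $O((se^{-\sqrt s})^{\alpha_i})$.
\end{proof}

\section{Density of $\RR_0$}\label{secgen}
We prove Theorem \ref{thgen} in this section. By Theorem \ref{thopen}, only the density statements remain.

First, data with $T<\infty$ are dense in $X$, by Kaplan's classical argument. Indeed, suppose that $U_0\ge\epsilon\one$ on a ball of radius $r$. Let $X_i$ be the average of $u_i$ against the first Dirichlet eigenfunction of that ball. Jensen's inequality and \eqref{young} give
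\[
(X_1X_2)'\ge c(X_1X_2)^\nu-Cr^{-2}X_1X_2.
\]
So $T<\infty$ if $r$ is large.

It remains to approximate a given $\tilde U_0\in X$ with $T(\tilde U_0)<\infty$ by data $U_0\in\RR_0$ with $U_0\ge\tilde U_0$. The blow-up times then converge, by monotonicity and lower semicontinuity. There are five steps:\\
- in Step 1, we select $U_0$ by sliding a paraboloid under the graph of $T$;\\
- in Step 2, we attach a linear functional to each blow-up point;\\
- in Step 3, the first variation shows that there is only one blow-up point;\\
- in Step 4, the second variation gives an integral bound;\\
- in Step 5, this bound rules out degeneracy.

\step{Step 1: Sliding a paraboloid}
The function
\[
\varphi(x)=\sup_{x'}e^{-|x-x'|}\big(|\tilde U_0(x')|+e^{-|x'|}\big)
\]
is a weight for $\tilde U_0$, and it vanishes at infinity. Let $h_0=\varphi\one$. Choose compactly supported continuous functions $(h_j)_{j\ge1}$ whose span is dense in $C_0(\R^N)^2$, with $|h_j|\le2^{-j}\varphi$. For $\lambda\in l^2(\mathbb N)$, with norm $|\lambda|$, set $h^\lambda=\sum\lambda_jh_j$. The map $\lambda\mapsto h^\lambda$ is compact, and $|h^\lambda|\le2|\lambda|\varphi$.

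Given $r>0$, let $K=2T(\tilde U_0)/r^2$. The function
\[
\lambda\mapsto T(\tilde U_0+2r\varphi\one+h^\lambda)+K|\lambda|^2
\]
is weakly lower semicontinuous on the ball $|\lambda|\le r$, where all the data are at least $\tilde U_0$. Its value is at most $T(\tilde U_0)$ at the center, and at least $2T(\tilde U_0)$ on the boundary. So it has an interior minimum point.

Let $U_0$ be the corresponding datum, and $T=T(U_0)$. Then $0\le U_0-\tilde U_0\le4r\varphi\one$. Moreover, for some bounded linear form $\gamma$ on $l^2(\mathbb N)$,
\begin{equation}\label{parab}
T(U_0+h^\lambda)\ge T-\gamma(\lambda)-K|\lambda|^2\quad\mbox{for small }|\lambda|.
\end{equation}
In particular, $U_0\in\RR$, and $U\in\mathcal F_M$ for some $M$. Since $r$ is arbitrary, it suffices to prove that $U_0\in\RR_0$.

\step{Step 2: The functional attached to a blow-up point}
Let $x_0$ be a blow-up point of $U$. We consider solutions $z$ of \eqref{linu} starting from bounded, uniformly continuous data at some time before $T$. In the variables \eqref{defw}, the functions
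\begin{equation}\label{defG}
G=E^{-1}(T-t)^{\Lambda+1}z\quad\mbox{and}\quad Z=e^{s/2}G
\end{equation}
solve \eqref{linj} with $V=B'(Q)$, for $j=0$ and $j=1$ respectively.

\begin{lem}\label{lemell}
The limit $\ell(z)=\lim_{s\to\infty}\mean{G(s)}$ exists, and $\ell(\partial_tU)=1$. There is a function $\eta(s)\to0$, independent of $z$, such that for large $s$,
\begin{equation}\label{ell}
|\ell(z)-\mean{G(s)}|\le\eta(s)\|G(s)\|.
\end{equation}
\end{lem}
\begin{proof}
For $z=\partial_tU$, the function $G$ is $G_0=E^{-1}(D\Delta W+F(W))$. It is bounded, and $\|G_0-\one\|\to0$ by Proposition \ref{propconv}(ii).

For general $z$, set $a(s)=\mean G/\mean{G_0}$ and $G^\sharp(s)=G(s)-a(s)G_0(s)$. Given a small $\eta$, apply Lemma \ref{lemstep} at a large time $s$ to the solution $G-a(s)G_0$, whose mean vanishes at that time. We get
\[
|a(s+\tau)-a(s)|+\|G^\sharp(s+\tau)\|\le C\eta\|G^\sharp(s)\|\quad\mbox{for }\tau\in[L,2L].
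\]
By iteration, $G^\sharp\to0$, the function $a$ converges, and $|a(\infty)-a(s)|\le C\eta\|G(s)\|$. Since $\eta$ is arbitrary and $\mean{G_0}\to1$, the lemma follows.
\end{proof}

We write $\ell_t(g)=\ell(z)$, where $z(t)=g$. This linear functional is positive, hence bounded for the uniform norm. If $z$ is bounded from above, then $\ell(z)\le0$ by \eqref{defG}. Thus \eqref{convex} gives
\begin{equation}\label{support}
\ell_t(\tilde U(t)-U(t))\le0\quad\mbox{for every solution $\tilde U\ge0$ bounded on }[t,T].
\end{equation}

\step{Step 3: There is only one blow-up point}
Let $z^\lambda$ solve \eqref{linu} with $z^\lambda(0)=h^\lambda$.

\begin{cl}\label{cldense}
For each $t_1\in(0,T)$, the functions $z^\lambda(t_1)$ are dense in $C_0(\R^N)^2$.
\end{cl}
\begin{proof}
Suppose that a finite vector measure annihilates them. Solve the adjoint system $-\partial_t\Phi=D\Delta\Phi+F'(U)^{\rm T}\Phi$ backward from this measure at time $t_1$. Then $\Phi(t)\in L^1\cap L^\infty$ for $t<t_1$, and $\Phi(0)=0$ because the $h^\lambda$ are dense.

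We use the backward uniqueness theorem of Lions and Malgrange \cite{LM}. It states that, if $\mathsf A\ge0$ is self-adjoint on a Hilbert space $\mathsf H$, and $\phi\in H^1(0,\tau;\mathsf H)\cap L^2(0,\tau;{\rm Dom}\,\mathsf A)$ satisfies $\|\phi'+\mathsf A\phi\|_{\mathsf H}\le C\|\phi\|_{\mathsf H}$ and $\phi(\tau)=0$, then $\phi\equiv0$. Apply it with $\mathsf A=-D\Delta$ on $L^2$, after reversing time. We get $\Phi(t)=0$ for all $t<t_1$, so the measure is zero.
\end{proof}

Fix $\lambda\ne0$. For small $\epsilon>0$, let $U^\epsilon$ be the solution with data $U_0+\epsilon h^\lambda$, and set
\[
\tau_\epsilon=\epsilon\gamma(\lambda)+2K\epsilon^2|\lambda|^2,\qquad Y^\epsilon(t)=U^\epsilon(t-\tau_\epsilon)-U(t),\qquad t_0=T/2.
\]
By \eqref{parab}, $U^\epsilon(\cdot-\tau_\epsilon)$ is bounded on $[t_0,T]$. Hence \eqref{support} gives
\begin{equation}\label{negY}
\ell_t(Y^\epsilon(t))\le0\quad\mbox{for }t_0\le t<T.
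\end{equation}
Since $F$ is $C^1$, we have, uniformly in space and locally uniformly in $t\in[t_0,T)$,
\begin{equation}\label{expY}
Y^\epsilon/\epsilon\to z^\lambda-\gamma(\lambda)\partial_tU\quad\mbox{as }\epsilon\to0.
\end{equation}
Therefore $\ell(z^\lambda)\le\gamma(\lambda)$. Replacing $\lambda$ by $-\lambda$, we obtain
\begin{equation}\label{first}
\ell(z^\lambda)=\gamma(\lambda).
\end{equation}
The right-hand side does not depend on $x_0$. By Claim \ref{cldense}, all blow-up points define the same functional $\ell_t$ on $C_0(\R^N)^2$.

Fix a continuous function $\chi\ge0$ with compact support and $\chi(0)>0$, and let
\[
g_t(x)=\chi\Big(\frac{x-x_0}{\sqrt{T-t}}\Big)(T-t)^{-\Lambda-1}E\one.
\]
By \eqref{ell} at $x_0$, $\ell_t(g_t)\to\mean{\chi\one}>0$ as $t\to T$. At any other blow-up point, \eqref{ell} would give $\ell_t(g_t)\to0$. So $x_0$ is the only blow-up point.

\step{Step 4: The second variation}
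Assume now that $\gamma(\lambda)=0$, so that $\tau_\epsilon=O(\epsilon^2)$. By \eqref{convex},
\[
Y^\epsilon(t_0)\ge\epsilon z^\lambda(t_0)-C\epsilon^2\one.
\]
Hence $\ell_{t_0}(Y^\epsilon(t_0))\ge-C\epsilon^2$ by \eqref{first}. The function $Y^\epsilon$ solves \eqref{linu} with the source
\[
f^\epsilon=F(U+Y^\epsilon)-F(U)-F'(U)Y^\epsilon\ge0.
\]
Duhamel's formula and \eqref{negY} give
\[
\int_{t_0}^{t_1}\ell_t(f^\epsilon(t))\,dt=\ell_{t_1}(Y^\epsilon(t_1))-\ell_{t_0}(Y^\epsilon(t_0))\le C\epsilon^2,
\]
where $C$ does not depend on $t_1<T$.

We may assume that $\chi\le1$, and replace $f^\epsilon$ by $\chi(y)f^\epsilon$. Since $U>0$, the function $F$ is smooth near the values of $U$ on the support of $\chi(y)$. Divide by $\epsilon^2$, let $\epsilon\to0$ using \eqref{expY}, and then let $t_1\to T$. We obtain
\begin{equation}\label{second}
\int_{t_0}^T\ell_t\big(\chi(y)F''(U)[z^\lambda,z^\lambda]\big)\,dt<\infty\quad\mbox{whenever }\ell(z^\lambda)=0.
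\end{equation}
If $Z$ is associated with $z^\lambda$ by \eqref{defG}, then
\[
E^{-1}(T-t)^{\Lambda+1}F''(U)[z^\lambda,z^\lambda]\,dt=B''(Q)[Z,Z]\,ds.
\]
By \eqref{ell}, the integrand of \eqref{second} with respect to $ds$ is therefore at least
\begin{equation}\label{integrand}
\mean{\chi B''(Q)[Z,Z]}-\eta(s)\|\chi B''(Q)[Z,Z]\|.
\end{equation}

\step{Step 5: The blow-up point is nondegenerate}
Suppose that it is degenerate. By Proposition \ref{propclass}, $S(s)$ has an eigenvalue tending to $0$. Fix a small $\delta$, let $L$ be given by Lemma \ref{lemcone}, and take $s_1$ large. The constants below do not depend on $\delta$ or $s_1$. Choose a unit vector $e$ such that $|S(s_1+L)e|\le\delta$.

By Claim \ref{cldense}, both functions $(e\cdot y\pm\delta/2)\one$ can be approximated in the norm $\|\cdot\|$ by functions $Z(s_1)$ associated with some $z^\lambda$. By \eqref{ell}, $\ell$ takes opposite signs on two such approximations. A convex combination gives $\lambda$ such that
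\[
\ell(z^\lambda)=0,\qquad\|Z(s_1)-(e\cdot y)\one\|\le\delta.
\]
By \eqref{ell}, $|\mean Z|\le\eta(s)\|Z\|$, so \eqref{temp} holds for $s\ge s_1$. Set $\zeta=\mean{\nabla Z}$. Lemma \ref{lemcone}(ii) gives $\zeta(s_1+L)=e+O(\delta)$, and
\begin{equation}\label{Zlin}
\zeta\ne0,\qquad\|Z-(\zeta\cdot y)\one\|\le C\delta|\zeta|\quad\mbox{for }s\ge s_1+L.
\end{equation}

We have $\dot\zeta=\mean{\nabla[B'(Q)Z]}$. Using \eqref{Zlin}, Proposition \ref{propclass} and Lemma \ref{lemA}(ii), we find
\[
s\dot\zeta=S\zeta+O(\delta|\zeta|),\qquad s\,(S\zeta)^{\displaystyle\cdot}=S^2\zeta+O(\delta|\zeta|)=-S\zeta+O(\delta|\zeta|).
\]
The inequality $|S\zeta|<|\zeta|/4$ holds at time $s_1+L$. It persists, because at a time of equality we would have
\[
s\,\big(\log(|S\zeta|/|\zeta|)\big)^{\displaystyle\cdot}\le-1+\tfrac14+C\delta<0.
\]
It follows that $s(\log|\zeta|)^{\displaystyle\cdot}\ge-\frac13$. Hence $|\zeta(s)|^2s^{2/3}$ is nondecreasing, and $\int^\infty|\zeta|^2ds=\infty$.

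On the other hand, \eqref{Zlin} gives
\[
\chi B''(Q)[Z,Z]=\chi(\zeta\cdot y)^2(c_1,c_2)+O(\delta|\zeta|^2)
\]
uniformly in $y$. Since $\rho_1,\rho_2>0$, the quantity \eqref{integrand} is at least $c|\zeta|^2$. This contradicts \eqref{second}. Thus $U_0\in\RR_0$, and Theorem \ref{thgen} is proved. \qed

\section{A rigidity theorem for system \eqref{equ}}\label{secrig}
\begin{proof}[Proof of Theorem \ref{thrig}]
Assume that $U\not\equiv0$, and define $W$ by \eqref{defw} with $x_0=0$ and $T=0$. Then $0\le W\le M\one$ on $\R^N\times\R$, for some $M\ge\max(1,|\Gamma|)$. The function
\[
P=(-t)^{\Lambda+1}\partial_tU=D\Delta W+F(W)
\]
is bounded and nonnegative, and it solves
\begin{equation}\label{eqP}
\partial_sP=\LL P+(F'(W)-\Lambda-1)P.
\end{equation}
We first bound $P$ from below near the origin. We then compare the second derivatives of $W$ with $P$.

\step{Part 1: A lower bound for $P$}
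There is $s_*$ such that
\begin{equation}\label{lowanc}
\sup_{|y|\le R_0}|W(y,s)|\ge\epsilon_0\quad\mbox{for all }s\le s_*.
\end{equation}
Otherwise, Lemma \ref{lemzero}, applied at times tending to $-\infty$, would give $W\equiv0$.

Let $\mathcal K$ be the closure in $C^{2,1}_{\rm loc}$ of the translates $W(\cdot,\cdot+\sigma)$ with $\sigma\le s_*$. This set is compact. Each $\tilde W\in\mathcal K$ satisfies the bound in \eqref{lowanc} for $s\le0$. By the strong maximum principle and the coupling, both of its components are positive. In particular, $\tilde W$ is smooth, and the off-diagonal entries of $F'(\tilde W)$ are positive.

We claim that the associated function $\tilde P\ge0$ is positive. Suppose that one of its components vanishes at some point. By \eqref{eqP} and the strong maximum principle, both components vanish at all earlier times. The corresponding solution $\tilde U$ of \eqref{equ} is then stationary for very negative $t$. Since $(-t)^\Lambda\tilde U$ is bounded, $\tilde U$ vanishes, which is a contradiction.

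By compactness, with $R$ given by Lemma \ref{lemmax},
\[
P\ge c\one\quad\mbox{on }\mathcal Z=\{|y|\le R,\ s\le s_*\},\qquad\mbox{for some }c>0.
\]

\step{Part 2: Convexity of $W$}
Fix a unit vector $e$, and set
\[
\kappa=\min_{i=1,2}\ \inf_{\mathcal Z}\frac{\partial_e^2w_i}{P_i},\qquad G=\partial_e^2W-\kappa P.
\]
By Part 1, $\kappa$ is finite. The function $G$ is bounded, is nonnegative on $\mathcal Z$, and satisfies
\begin{equation}\label{eqG}
\partial_sG=\LL G+(F'(W)-\Lambda-1)G+F''(W)[\partial_eW,\partial_eW].
\end{equation}
The last term is nonnegative. By Lemma \ref{lemmax}(iii), $G\ge0$ on $\R^N\times(-\infty,s_*]$.

Translate in $s$ along a minimizing sequence for $\kappa$, and pass to the limit. We obtain $\tilde W\in\mathcal K$ such that $\tilde G=\partial_e^2\tilde W-\kappa\tilde P$ is nonnegative for $s\le0$, and $\tilde G_i(y_0,0)=0$ for some $i$ and $y_0$. The strong maximum principle gives $\tilde G_i\equiv0$ for $s\le0$.

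Let $i'$ be the other index. The $i$-th equation of \eqref{eqG} now says that a combination of $\tilde G_{i'}$ and $(\partial_e\tilde w_{i'})^2$, with positive coefficients, vanishes. So both terms vanish. Consequently $\kappa\tilde P_{i'}=\partial_e^2\tilde w_{i'}=0$, and $\kappa=0$.

We have shown that $\partial_e^2W\ge0$ for $s\le s_*$, in every direction $e$. A bounded convex function on $\R^N$ is constant. Hence $U$ does not depend on $x$ for very negative $t$, and then for all $t<0$ by uniqueness.

Finally, the ODE $U'=F(U)$ conserves $u_1^{q+1}/(q+1)-u_2^{p+1}/(p+1)$. This quantity is zero, because $U\to0$ as $t\to-\infty$. The positive part of its zero level set is the single orbit $(T_0-t)^{-\Lambda}\Gamma$. Since $U$ exists for all $t<0$, we have $T_0\ge0$.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lemmax} and \ref{lemzero}}\label{appmax}
\begin{proof}[Proof of Lemma \ref{lemmax}]
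We have $\LL_i\psi^m=(-\frac m2+O(\psi^{-2}))\psi^m$. Thus $\LL_i\psi^m+(M_1+1)\psi^m$ is bounded above, and it is negative for $|y|\ge R$ if $R$ is large.

For (i), compare $\pm Z$ with a multiple of the supersolution $(e^{-\tau}\psi^m+C(e^{M_1\tau}-1))\one$. For (ii), compare $\pm Z$ with a multiple of $\psi^m\one$ on $\{|y|\ge R\}$. For (iii), comparison on $\{|y|\ge R\}$ gives
\[
Z(s)\ge-\|Z\|_{L^\infty}e^{-(s-s')}\psi^m\one\quad\mbox{for }s'\le s\le s_0,
\]
and we let $s'\to-\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemzero}]
Set $\sigma=s-s_0$, $\delta=\frac13\min(\alpha_1,\alpha_2)$ and $\Psi=(1+|y|^2/r^2)^{m/2}$. We fix $r$ so large that $d_i\Delta\Psi\le\delta\Psi$. Note that $y\cdot\nabla\Psi\ge0$ everywhere, and that $\frac12y\cdot\nabla\Psi\ge\frac m4\Psi$ for $|y|\ge r$.

The difference of two solutions satisfies $\partial_sZ=\LL Z-\Lambda Z+\mathcal CZ$, where $\mathcal C$ is off-diagonal with entries in $[0,m/4]$. There is $\epsilon_1>0$ such that these entries are at most $\delta$ wherever both solutions are at most $\epsilon_1$. As long as this holds on $\{|y|\le r\}$, the function $e^{-\delta\sigma}\Psi\one$ is a supersolution.

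Take $\epsilon_0=2^{-m/2-1}\epsilon_1$, and $R_0$ such that $\epsilon_0\Psi\ge M$ for $|y|\ge R_0$. Compare each solution with the zero solution. A continuity argument gives $|W|,|\tilde W|\le\epsilon_0e^{-\delta\sigma}\Psi$. Comparing the two solutions with each other, we then get
\[
|W-\tilde W|\le Ce^{-\delta\sigma}\Psi\,\|W(s_0)-\tilde W(s_0)\|.
\]

It remains to improve the rates. We have $e^{\tau\LL_i}\psi^n\le C_n\psi^n$ for every $n$. Suppose that $\partial_sg=\LL_ig-\alpha_ig+f$, with $\|g(s_0)\|_n\le1$, $\|f(s)\|_n\le e^{-\gamma\sigma}$ and $\gamma\ne\alpha_i$. Duhamel's formula then gives
\[
\|g(s)\|_n\le Ce^{-\min(\gamma,\alpha_i)\sigma}.
\]
If $\gamma=\alpha_i$, we first decrease $\gamma$ slightly.

Apply this alternately to the two equations for $W$, enlarging $n$ each time. The rates $(\gamma_1,\gamma_2)$ improve by the rules $\gamma_1\leftarrow\min(\alpha_1,p\gamma_2)$ and $\gamma_2\leftarrow\min(\alpha_2,q\gamma_1)$. Since $p\alpha_2>\alpha_1$, $q\alpha_1>\alpha_2$ and $pq>1$, they reach $(\alpha_1,\alpha_2)$ in finitely many steps. The same holds for $\tilde W$.

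For $W-\tilde W$, the rules are now $\gamma_1\leftarrow\min(\alpha_1,\gamma_2+(p-1)\alpha_2)$ and $\gamma_2\leftarrow\min(\alpha_2,\gamma_1+(q-1)\alpha_1)$. These also reach $(\alpha_1,\alpha_2)$ in finitely many steps.
\end{proof}

\section{Properties of the operator $\A$}\label{appA}
\begin{proof}[Proof of Lemma \ref{lemA}]
(i) The matrix $J$ generates a Markov chain $I_\tau$ on $\{1,2\}$, with invariant law $\pi=(k_2,k_1)/(k_1+k_2)$. The operator $\A$ generates this chain together with an Ornstein--Uhlenbeck process of diffusivity $d_{I_\tau}$. Let $\mathcal G_\Sigma$ be the centered Gaussian density with covariance $\Sigma\,{\rm Id}$. Conditioning on the chain, we get
\begin{equation}\label{mehler}
(e^{\tau\A}g)_i(y)=\mathbb E_i\big[(g_{I_\tau}*\mathcal G_{\Sigma_\tau})(e^{-\tau/2}y)\big],\qquad\Sigma_\tau=2\int_0^\tau e^{\sigma-\tau}d_{I_\sigma}\,d\sigma.
\end{equation}
Using the stationary chain, define
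\[
\rho_i=\mathbb E[1_{\{I_0=i\}}\mathcal G_\Sigma],\qquad\Sigma=2\int_{-\infty}^0e^\sigma d_{I_\sigma}\,d\sigma\in[2\min_id_i,\,2\max_id_i].
\]
These are positive radial Schwartz functions, and they form an invariant law of the process. By \eqref{mehler},
\[
\mean{\nabla^je^{\tau\A}g}=e^{-j\tau/2}\mean{\nabla^jg}.
\]
The functions $\one$, $(\zeta\cdot y)\one$ and $H_A$ are eigenfunctions of $\A$, with eigenvalues $0$, $-\frac12$ and $-1$. Here $1+J$ is invertible, because the eigenvalues of $J$ are $0$ and $-(k_1+k_2)<-2$. The algebraic statements about the $\Pi_j$ follow.

Let $\mathcal X$ be the space of continuous $g$ with $\|g\|_n<\infty$. Let $\mathcal P$ be the invariant subspace of pairs of polynomials of degree at most $2$. On $\mathcal P$, the operator $\A$ is triangular with respect to the degree $j$, with diagonal blocks $J-j/2$. Apart from those carried by the ranges of the $\Pi_j$, its eigenvalues are therefore less than $-2$.

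For $\tau\ge1$, $\Sigma_\tau$ is bounded above and below. Hence the function $g_{I_\tau}*\mathcal G_{\Sigma_\tau}$ differs from its Taylor polynomial of degree $2$ at the origin by at most $C\|g\|_n|x|^3\psi(x)^{n-3}$ at the point $x$. Taking $x=e^{-\tau/2}y$, we see that $e^{\tau\A}$ has norm at most $Ce^{-3\tau/2}$ on $\mathcal X/\mathcal P$.

The spectrum of an operator lies in the union of its spectra on a closed invariant subspace and on the quotient. So the spectral radius of $e^{\A}$ on $\bigcap_j\ker\Pi_j$ is at most $e^{-3/2}$. Since $e^{\tau\A}$ is uniformly bounded for $\tau\in[0,1]$, \eqref{gap} follows.

\medskip

(ii) We have $\int\rho_i=\pi_i$. Write $\int y_1^2\rho_i=2\pi_i\tilde\omega_i$. Apply $\mean{\A g}=0$ to $g=(y_1^2,0)$ and $g=(0,y_1^2)$, and use $k_1\pi_1=k_2\pi_2$. We find $(1-J)\tilde\omega=(1,\mu)$.

Set $r_1=1+\alpha_1-\alpha_2$ and $r_2=1-\alpha_1+\alpha_2$. Then $c_i=k_ir_i$, so that $c_i\pi_i=\bar kr_i$ with $\bar k=k_1k_2/(k_1+k_2)$. The column sums of $1-J$ are $(r_1,r_2)$, and those of $1+J$ are $(r_2,r_1)$. Therefore
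\begin{equation}\label{alg}
r_1\tilde\omega_1+r_2\tilde\omega_2=1+\mu=r_2\omega_1+r_1\omega_2.
\end{equation}
Now $B_0'(H_A)\one=(c_1H_{A,2},c_2H_{A,1})$, and
\[
\nabla[(\zeta\cdot y)H_{A,i}]=(\zeta\cdot y)Ay+H_{A,i}\,\zeta.
\]
Since the $\rho_i$ are radial, we obtain
\begin{align*}
\mean{\nabla[(\zeta\cdot y)B_0'(H_A)\one]}={}&2\bar k\,(r_1\tilde\omega_1+r_2\tilde\omega_2)\,A\zeta\\
&+\bar k\,\big[r_1(\tilde\omega_1-\omega_2)+r_2(\tilde\omega_2-\omega_1)\big](\tr A)\,\zeta.
\end{align*}
By \eqref{alg}, this equals $2\bar k(1+\mu)A\zeta$. Finally, \eqref{defb} says exactly that $4b\bar k(1+\mu)=1$.
\end{proof}

\end{document}
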